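# Smooth rigid bodies never collide in a two-dimensional viscous fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider finitely many rigid bodies moving in an incompressible Navier–Stokes fluid in a bounded planar container, with no-slip conditions. We prove that if all boundaries are of class $C^{2,1}$, no finite-energy weak solution develops a contact in finite time. The number and shapes of the bodies, the container and the size of the data are arbitrary. Consequently, strong solutions are global. We also show that collisions occur in $C^{1,\alpha}$ containers for every $\alpha<1$.

## 1. The problem and the results

Well-posedness theorems for fluid–rigid body systems usually hold only until the first contact. An example is the continuation alternative of Al Baba, Ghosh, Muha and Nečasová [1]. Like much of the literature, that paper motivates slip conditions by the *no-collision paradox*: smooth bodies with no-slip conditions should never touch. The paradox has been proved only for special geometries. We prove it for all smooth geometries in the plane.

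### Setting

Let $\Omega\subset\mathbb R^2$ be a bounded domain. The bodies $S_1(0),\dots,S_N(0)\subset\Omega$ are pairwise disjoint closures of connected open sets. The fluid has density $1$ and viscosity $\nu>0$. Each body carries a positive Lipschitz density, and $\rho(t)$ denotes the overall density.

We call the components of $\mathbb R^2\setminus\Omega$ *walls* and treat them as additional, motionless sets $S_i$. Bodies and walls together are called *solids*.

Let $H$ be the space of divergence-free fields in $H^1_0(\Omega)$, extended by zero. Write $\|\cdot\|$ for the $L^2$ norm and
$$\mathcal E(v,w)=\nu\int\nabla v:\nabla w.$$

A **weak solution** on $(0,T)$ consists of Lipschitz curves of rigid motions $R_i(t)$, with $S_i(t)=R_i(t)S_i(0)$, and a field $u\in L^\infty(0,T;L^2)\cap L^2(0,T;H)$ equal to $\dot R_i\circ R_i^{-1}$ on $S_i(t)$, such that
$$\int_0^T\Big[\int\rho u\cdot(\partial_t\varphi+u\cdot\nabla\varphi)-\mathcal E(u,\varphi)+\int\rho f\cdot\varphi\Big]dt=0. \tag{1.1}$$
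Here $\varphi\in C_c^\infty((0,T)\times\Omega)$ is any divergence-free field that is rigid in a space-time neighbourhood of each body. This is the usual weak form of the Navier–Stokes equations coupled to Newton's laws with no slip.

### Previous results

Global weak solutions, possibly with contacts, were constructed by San Martín, Starovoitov and Tucsnak [16] and by Feireisl [4]. In two dimensions, strong solutions exist and are unique until the first contact [3, 18, 6]. Glass and Sueur [8] proved uniqueness of weak solutions for one body until contact, and noted that "it is not known in general whether or not a collision may happen."

Contact has been excluded in the following cases:

- disks, by Hesla [9], Hillairet [10] and Sabbagh [15];
- spheres in three dimensions, above a plane or in the whole space [12, 11];
- one body with a $C^{1,\alpha}$ tip translating vertically above a flat wall, where collision occurs exactly when $\alpha<1/2$, by Gérard-Varet and Hillairet [6];
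- one ellipse translating transversally and rotating in a straight channel too wide for two simultaneous contacts, by Bonheure, Hillairet, Patriarca and Sperone [2].

### New results

**Theorem A.** *Assume that $\Omega$ and the bodies have $C^{2,1}$ boundaries. Let $T<\infty$ and $f\in L^2((0,T)\times\Omega)$. Then every weak solution on $(0,T)$ satisfies*
$$\inf_{0\le t<T}\operatorname{dist}(S_i(t),S_j(t))>0$$
*for every pair of distinct solids.*

No convexity, symmetry or smallness is assumed. The theorem covers rolling, grazing, and simultaneous approaches of several bodies at different rates.

**Corollary B.**

1. *Suppose the boundaries are $C^{2,1}$, the bodies are homogeneous, $u_0\in H$ is rigid on each body, and $f\in L^2_{\rm loc}([0,\infty);W^{1,\infty})$. Then there is a unique strong solution on $[0,\infty)$.*
2. *For one smooth, simply connected body in a smooth container, with $f=0$, the Leray solution of [8] is unique for all time, for every finite-energy initial datum.*

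A strong solution here is a weak solution with $u\in L^\infty H^1\cap L^2W^{1,p}$ for all $p<\infty$ and $\partial_tu\in L^2L^2$, locally in time.

*Proof.* For the data in part 1 and $C^{1,\alpha}$ boundaries, $0<\alpha\le1$, [6, Theorem 1] gives a unique maximal strong solution. Its lifespan is finite only if the minimal distance between solids tends to zero. In the setting of part 2, [8, Theorems 3 and 4] give a global Leray solution that is unique on every contact-free interval $[0,T]$. Theorem A excludes contact in both cases. ∎

**Theorem C.** *For every $\alpha\in(0,1)$ there are a $C^{1,\alpha}$ container, a homogeneous disk and an initial velocity in $H$ for which the strong solution with $f=0$ reaches contact in finite time.*

Thus the threshold $\alpha=1/2$ of [6] is specific to head-on motion. Theorem A also fails in three dimensions [13], and for forces that are only in $L^2H^{-1}$ [17]. For collisions under slip conditions, see [7]. We leave open the regularity range from $C^{1,1}$ up to, but excluding, $C^{2,1}$.

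### Idea of the proof

Suppose that a first contact occurs at time $T$. Let $D(t)$ measure the dissipation forced by relative motion in the closing gaps.

First, the relative displacement of the colliding solids during $[t_0,T]$ is at most
$$\varepsilon\approx\Big(\int_{t_0}^T D^{1/2}\Big)^2.$$
Second, we compare $u$ with a flow in which these solids are glued together, and obtain
$$\int_{t_0}^T D\lesssim\varepsilon\,(1+\|\nabla u(t_0)\|^2).$$
The factor $\varepsilon$ cancels, leaving $1+\|\nabla u(t_0)\|^2\gtrsim (T-t_0)^{-1}$. This contradicts finite dissipation. No asymptotic expansion of the drag is needed.

The gap estimates develop ideas of Starovoitov [17]. The gluing is motivated by the observation in [16] that touching bodies have no relative velocity. We also use the change of variables of [14, 18], the classical relative energy method, and Aubin–Nitsche duality.

### Conventions

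In §§2–4 we assume, for contradiction, that $T>0$ is the first contact time, and we consider times sufficiently close to $T$. Constants in $\lesssim$ and $\approx$ may depend on the solution and on its configuration at time $T$. They do not depend on $t$, $t_0$, $\varepsilon$, $\lambda$, or the auxiliary fields being estimated.

Every $W\in H$ has a stream function $\psi\in H^2_{\rm loc}(\mathbb R^2)$, with $W=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi)$. Rigid fields have stream functions in
$$\mathcal P=\operatorname{span}\{1,\xi_1,\xi_2,|\xi|^2\},$$
on which we fix a norm $|\cdot|_{\mathcal P}$.

We also fix a smooth $\theta:\mathbb R\to[0,1]$ with $\theta=1$ on $(-\infty,1/3]$ and $\theta(s)+\theta(1-s)=1$.

## 2. Kinematics of a closing gap

Put $K_i=S_i(T)$, $K=\bigcup K_i$ and $F=\mathbb R^2\setminus K$. Let $Z$ be the nonempty compact set of contact points. The $K_i$ have disjoint interiors. Hence each $z\in Z$ belongs to exactly two of them, say $K_i$ and $K_j$, and their boundaries are tangent at $z$.

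Use positively oriented orthonormal coordinates $(x,y)$ moving with $S_i(t)$, with origin at $z$ at time $T$ and $x$-axis along the tangent. A small square $|x|,|y|<\delta$ meets no other solid, and in it
$$S_i(t)=\{y\le a(x)\},\qquad S_j(t)=\{y\ge b(x,t)\}.$$
The graphs are uniformly $C^{2,1}$, and $b(\cdot,t)\to b(\cdot,T)$ in $C^2$. The region between them is the *gap*. Its width $r=b-a$ is positive for $t<T$.

Call $W\in H$ *$t$-admissible* if it is rigid on every $S_k(t)$. Its stream function $\psi$ then equals some $P_k\in\mathcal P$ on $S_k(t)$. The *jump* of $W$ at $z$ is $P=P_j-P_i$. Define
$$Q_t(P)=\int_{-\delta}^{\delta}\left(\frac{P(x,b)^2}{r^3}+\frac{(\partial_yP)(x,b)^2}{r}\right)dx.$$
The function $\psi-P_i$ vanishes below the gap and equals $P$ above it, and $|\nabla^2P_i|\lesssim\|\nabla W\|$. Taylor's formula and Cauchy–Schwarz on vertical segments therefore give
$$Q_t(P)\lesssim\|\nabla W\|^2. \tag{2.1}$$

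When $P$ is the jump of $u(t)$, write $q_z(t)=Q_t(P)^{1/2}$ and $p(x,t)=P(x,b(x,t))$. By (2.1), $q_z$ is square integrable up to $T$. The upper graph moves with velocity $\nabla^\perp P$ in our coordinates, so
$$\partial_tr=\partial_xP+b_x\,\partial_yP=\partial_xp. \tag{2.2}$$

**Lemma 1 (contacts are nondegenerate).** *At every $z\in Z$ we have $r_{xx}(0,T)>0$.*

*Proof.* Otherwise $r(x,T)\lesssim|x|^3$. For $0<\lambda<\delta$ put
$$\mu(t)=\lambda^3+\frac1\lambda\int_{-\lambda}^{\lambda}r(x,t)\Big(1-\frac{x^2}{\lambda^2}\Big)dx.$$
On $[-\lambda,\lambda]$, the nonnegative function $r$ is within $C\lambda^3$ of a quadratic polynomial. Equivalence of norms on quadratic polynomials gives $\sup_{|x|\le\lambda}r\lesssim\mu$. By (2.2) and an integration by parts,
$$|\mu'|\lesssim\lambda^{-2}\int_{-\lambda}^\lambda|p|\,dx\lesssim\lambda^{-3/2}\mu^{3/2}q_z.$$
Thus $\big|\frac{d}{dt}(\lambda^3/\mu)^{1/2}\big|\lesssim q_z$.

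At time $T$ we have $\lambda^3/\mu\gtrsim1$. Fix $t<T$, independently of $\lambda$, with $\int_t^Tq_z$ sufficiently small. Then $r(0,t)\lesssim\mu(t)\lesssim\lambda^3$ for all $\lambda\in(0,\delta)$. Hence $r(0,t)=0$, a contradiction. ∎

Contact points are therefore isolated, and $Z$ is finite. Shrink $\delta$ so that $r_{xx}\approx1$ in each square. Then $r(\cdot,t)$ attains its minimum $h=h_z(t)$ at a unique point $x_t$, which tends to $0$ as $t\to T$, and
$$r(x,t)\approx h+(x-x_t)^2. \tag{2.3}$$

**Lemma 2.** *Let $P\in\mathcal P$ and $\eta=h^{1/4}Q_t(P)^{1/2}$. Then*
$$|P|_{\mathcal P}\lesssim\eta,\qquad \big|\partial_x[P(x,b)]\big|_{x=x_t}\lesssim h^{1/2}\eta,\qquad |P(x,y)|\lesssim\eta\,r(x,t)\ \text{ in the gap.}$$

*Proof.* Set $\ell=h^{1/2}$, $s=x-x_t$, $\xi_t=(x_t,b(x_t,t))$ and $n=y-b(x_t,t)-b_x(x_t,t)s$. Write
$$P=c_0+c_1s+c_2n+c_3|\xi-\xi_t|^2.$$
On the upper graph,
$$n=O(s^2),\qquad |\xi-\xi_t|^2=(1+b_x(x_t,t)^2)s^2+O(|s|^3),\qquad \partial_yP=c_2+O(|c_3s|).$$
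For $|s|\le\ell$ we have $r\approx\ell^2$. On this interval, the root mean squares of $P(x,b)$ and $(\partial_yP)(x,b)$ are thus $O(\ell^2\eta)$ and $O(\eta)$. Equivalence of norms on quadratic polynomials yields
$$|c_2|\lesssim\eta+\ell|c_3|,\qquad |c_0|+\ell|c_1|+\ell^2|c_3|\lesssim\ell^2(\eta+|c_2|+\ell|c_3|).$$
Since $\ell$ is small, we obtain
$$|c_0|\lesssim\ell^2\eta,\qquad |c_1|\lesssim\ell\eta,\qquad |c_2|+|c_3|\lesssim\eta.$$
This proves the first two claims. By (2.3) it also proves the third on the upper graph. The bound $|\nabla P|\lesssim\eta$ extends it across the gap. ∎

Define
$$D(t)=\sum_{z\in Z}q_z(t)^2,\qquad L(t)=\int_t^TD^{1/2}.$$
Each $h_z$ is Lipschitz, with $h_z'=\partial_tr(x_t,t)$ almost everywhere. By (2.2) and Lemma 2, $|h_z'|\lesssim h_z^{3/4}q_z$. Integrating from $h_z(T)=0$ and using Lemma 2 again gives
$$h_z(t)^{1/4}\lesssim L(t),\qquad |\text{jump of }u(t)\text{ at }z|_{\mathcal P}\lesssim L(t)D(t)^{1/2}. \tag{2.4}$$
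In particular, $L(t)>0$ for $t<T$.

### Following the clusters

A *cluster* $\Gamma$ is a connected component of $K$. In each cluster choose a reference solid, which must be a wall if the cluster contains one.

For each cluster without a wall, take the stream polynomial of the velocity of its reference solid, normalized to vanish at the origin. Multiply it by a fixed smooth cutoff that equals $1$ near this cluster and $0$ near all others. Let $\Lambda(t)$ be $\nabla^\perp$ of the sum of these products. It is compactly supported in $\Omega$, and all its spatial derivatives are bounded uniformly in time.

Let $X_t$ be the flow of $\Lambda$ with $X_T=\mathrm{id}$. It preserves area and satisfies $\|X_t-\mathrm{id}\|_{C^k}\le C_k(T-t)$. On a fixed neighbourhood of each cluster it coincides with the rigid motion of the reference solid.

The set $K_i^t=X_t^{-1}S_i(t)$ is a rigid image of $K_i$. Its velocity is bounded by a sum of jumps along a chain of contacts joining $K_i$ to the reference solid. By (2.4), its points are displaced from their final positions by at most $C_0L(t)^2$.

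Fix $t_0<T$ close to $T$ and put
$$J=[t_0,T),\qquad \varepsilon=C_0L(t_0)^2>0. \tag{2.5}$$
Then $\varepsilon\to0$ as $t_0\to T$. For all $t\in J$,
$$K_i^t\text{ is a rigid displacement of }K_i\text{ by at most }\varepsilon,\qquad h_z(t)^{1/4}\lesssim\varepsilon^{1/2}. \tag{2.6}$$

Finally, define $\mathcal T_tV=(\nabla X_t\,V)\circ X_t^{-1}$, so that $\mathcal T_t\nabla^\perp\psi=\nabla^\perp(\psi\circ X_t^{-1})$. This map and its inverse are uniformly bounded on $L^2$, $H$ and $W^{1,4}$. Moreover,
$$\partial_t(\mathcal T_tV)=\mathcal T_tV'+B_t\mathcal T_tV,\qquad B_tv=v\cdot\nabla\Lambda-\Lambda\cdot\nabla v. \tag{2.7}$$

## 3. The glued Stokes problem

Let $\mathcal V\subset H$ be the closed subspace of fields whose stream function equals a single polynomial $P_\Gamma\in\mathcal P$ on each cluster $\Gamma$. For $V\in\mathcal V$, write $V_\Gamma=\nabla^\perp P_\Gamma$.

Let $\Omega_\Gamma$ be the set of points of $\Omega$ within a small fixed distance of $\Gamma$, chosen so that these sets have disjoint closures. Put
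$$d=\operatorname{dist}(\cdot,Z),\qquad N_\varepsilon=\Big\{\xi:\operatorname{dist}\Big(\xi,\bigcup\partial K_i\Big)\le10\varepsilon\Big\}.$$
The trace inequality on curves parallel to the $\partial K_i$ gives
$$\|W\|_{L^2(N_\varepsilon)}\lesssim\varepsilon^{1/2}\|\nabla W\|\qquad(W\in H). \tag{3.1}$$

### A truncation operator

Suppose $W=\nabla^\perp\psi\in H$ has the following property: for each $\Gamma$ there is $P_\Gamma\in\mathcal P$ such that $\psi=P_\Gamma$ on $\{\xi\in K_i:\operatorname{dist}(\xi,\partial K_i)>\varepsilon\}$ for every $K_i\subset\Gamma$. All fields in $\mathcal V$ have this property.

Choose $\chi_\Gamma$ equal to $1$ within distance $2\varepsilon$ of $\Gamma$ and to $0$ beyond distance $3\varepsilon$, with $|\nabla^k\chi_\Gamma|\lesssim\varepsilon^{-k}$ for $k\le2$. Define
$$EW=W-\sum_\Gamma\nabla^\perp\big(\chi_\Gamma(\psi-P_\Gamma)\big).$$
The operator $E$ is linear, and $W-EW$ is supported in $N_\varepsilon$. The stream function of $EW$ equals $P_\Gamma$ within distance $2\varepsilon$ of $\Gamma$, so $EW\in\mathcal V$.

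Every ball of radius $7\varepsilon$ centred in the support of $\chi_\Gamma(\psi-P_\Gamma)$ lies in $N_\varepsilon$. It also contains a ball of radius $\varepsilon$ on which $\psi=P_\Gamma$. Apply Poincaré's inequality to $\psi-P_\Gamma$ and to its gradient on a cover by such balls with bounded overlap. This gives
$$\begin{gathered}\|W-EW\|\lesssim\|W\|,\\ \varepsilon^{-1}\|W-EW\|+\|\nabla(W-EW)\|\lesssim\|\nabla W\|_{L^2(N_\varepsilon)}+\varepsilon^{1/2}\|\nabla W\|.\end{gathered} \tag{3.2}$$
The last term accounts for the constant matrices $\nabla^2P_\Gamma$ on a set of area $O(\varepsilon)$.

### Regularity in the cusps

**Lemma 3.** *Suppose $V\in\mathcal V$ and $G\in L^2(\Omega)$ satisfy*
$$\mathcal E(V,\Phi)=\int G\cdot\Phi\qquad\text{for all }\Phi\in\mathcal V. \tag{3.3}$$
*Then*
$$\|\nabla V\|+\|\nabla^2V\|_{L^2(F)}+\sum_\Gamma\|d^{-2}\nabla(V-V_\Gamma)\|_{L^2(\Omega_\Gamma)}\lesssim\|G\|, \tag{3.4}$$
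$$\|\nabla V\|_{L^4}^2+\varepsilon^{-1}\|\nabla V\|_{L^2(N_\varepsilon)}^2\lesssim\|\nabla V\|\,\|G\|. \tag{3.5}$$

*Proof.* Testing with $V$ gives $\|\nabla V\|\lesssim\|G\|$. Also $|\nabla V_\Gamma|\lesssim\|\nabla V\|$, which handles the rigid parts.

The space $\mathcal V$ contains all divergence-free fields in $C_c^\infty(F)$, because their stream functions are constant on each cluster. Hence, near $\Gamma$, the field $Y=V-V_\Gamma$ solves the Stokes system in $F$ with force $G$ and zero boundary values.

We use the standard local Stokes estimate [5, §§IV.4–IV.5]. In the interior, or along a $C^2$ no-slip boundary, it bounds the $H^2$ norm of the velocity by its $H^1$ norm and the $L^2$ norm of the force on a slightly larger set. The pressure is eliminated by Nečas' inequality. Away from $Z$, this estimate and the Ladyzhenskaya and trace inequalities prove the lemma.

It remains to consider a gap at time $T$, where $r\approx x^2$ and $d\approx|x|$. Write $Y=\nabla^\perp\zeta$, with $\zeta=0$ on both solids. On each vertical segment,
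$$\int|\zeta|^2dy\lesssim r^2\int|\nabla\zeta|^2dy\lesssim r^4\int|\nabla^2\zeta|^2dy. \tag{3.6}$$

For $0<\lambda<1$, let $\varrho=(x^2+\lambda^2)^{1/2}$ and $\omega=\chi(x)\varrho^{-4}$. Here $0\le\chi\in C_c^\infty(-\delta,\delta)$ equals $1$ near $0$. Then $|\omega^{(k)}|\lesssim\varrho^{-4-k}$ for $k\le2$, and $r\lesssim\varrho^2$.

The field $\nabla^\perp(\omega\zeta)$, extended by zero outside the gap, belongs to $\mathcal V$. Insert it into (3.3) and use (3.6). For $I=\int_{\rm gap}\varrho^{-4}|\nabla^2\zeta|^2$ we get
$$I\lesssim\|G\|^2+\int_{\rm gap}\varrho^{-3}|\nabla^2\zeta|^2+\|G\|I^{1/2}\lesssim\|G\|^2+\|G\|^{1/2}I^{3/4}+\|G\|I^{1/2}.$$
Thus $I\lesssim\|G\|^2$. Letting $\lambda\to0$ proves the weighted bound in (3.4).

Now cut the gap by vertical segments into cells $\mathcal C$ of length comparable to $x^2$. Let $\mathcal C^*$ be the union of $\mathcal C$ and its two neighbours. After dilation to unit size, the $\mathcal C^*$ are channels of length and width comparable to $1$, with uniformly $C^2$ walls. The local Stokes estimate gives
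$$\|\nabla^2Y\|_{L^2(\mathcal C)}\lesssim\|G\|_{L^2(\mathcal C^*)}+\|x^{-2}\nabla Y\|_{L^2(\mathcal C^*)}.$$
Squaring and summing completes the proof of (3.4).

The rescaled Ladyzhenskaya and one-dimensional Sobolev inequalities give
$$\|\nabla Y\|_{L^4(\mathcal C)}^2+\int\sup_{y:(x,y)\in\mathcal C}|\nabla Y|^2dx\lesssim\|\nabla Y\|_{L^2(\mathcal C)}\Big(\|\nabla^2Y\|_{L^2(\mathcal C)}+\|x^{-2}\nabla Y\|_{L^2(\mathcal C)}\Big).$$
The set $N_\varepsilon$ meets each vertical segment of the gap in length $O(\varepsilon)$. Summing over the cells proves (3.5). ∎

### Testing the glued problem with unglued fields

The next lemma is the central estimate. The final argument needs exactly the exponent $1/2$.

**Lemma 4.** *Let $V,G$ satisfy (3.3). Let $t\in J$, let $w$ be $t$-admissible, and put $W=\mathcal T_t^{-1}w$. Then*
$$\Big|\mathcal E(V,W)-\int G\cdot W\Big|\lesssim\varepsilon^{1/2}\|G\|\,\|\nabla W\|. \tag{3.7}$$
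*Moreover, the $\mathcal E$-orthogonal projection $W_0$ of $W$ onto $\mathcal V$ satisfies*
$$\|\nabla W_0\|\le\|\nabla W\|,\qquad\|W-W_0\|\lesssim\varepsilon^{1/2}\|\nabla W\|. \tag{3.8}$$

*Proof.* Normalize $\|\nabla W\|=1$. The stream function of $W$ equals some $P_i\in\mathcal P$ on $K_i^t$. Let $P_\Gamma$ be its polynomial on the reference solid of $\Gamma$.

Since $X_t$ is rigid near each cluster, (2.1) and Lemma 2 apply to the jumps of $W$. By (2.6), the corresponding quantities $\eta_z$ satisfy
$$\eta_z\lesssim h_z^{1/4}\lesssim\varepsilon^{1/2}. \tag{3.9}$$
Summing along chains of contacts gives $|P_i-P_\Gamma|_{\mathcal P}\lesssim\varepsilon^{1/2}$ for $K_i\subset\Gamma$.

*Step 1: removing the jumps.* Let $d_i=\operatorname{dist}(\cdot,K_i^t)$. For a small fixed $\delta_1>0$, put
$$\theta_i=\theta\Big(\frac{d_i}{\delta_1}\Big)\prod_{j\ne i}\theta\Big(\frac{d_i}{d_i+d_j}\Big),\qquad \Theta=\sum_\Gamma\sum_{K_i\subset\Gamma}\theta_i\,(P_i-P_\Gamma),\qquad W_1=\nabla^\perp\Theta.$$
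The function $\theta_i$ equals $1$ near $K_i^t$ and $0$ near the other solids. Hence $\Theta$ is constant on each wall, and $W_1\in H$ vanishes outside $\bigcup\Omega_\Gamma$. We claim that
$$\|W_1\|+\|d\,\nabla W_1\|\lesssim\varepsilon^{1/2},\qquad\|\nabla W_1\|\lesssim1. \tag{3.10}$$

Inside the solids, and outside small fixed balls around $Z$, the $\theta_i$ are uniformly bounded in $C^2$. The claim is immediate there.

In the gap near $z\in K_i\cap K_j$ we have $\theta_i+\theta_j=1$, so
$$\Theta=P_i-P_\Gamma+\theta_jP,\qquad P=P_j-P_i.$$
Since $d_i+d_j\approx r$, we have $|\nabla^k\theta_j|\lesssim r^{-k}$ for $k=1,2$. Lemma 2 gives
$$|\nabla(\theta_jP)|\lesssim\eta_z,\qquad|\nabla^2(\theta_jP)|\lesssim\eta_z/r.$$
By (2.3) and (3.9),
$$\int_{\rm gap}|\nabla^2(\theta_jP)|^2\lesssim\eta_z^2\int\frac{dx}{r}\lesssim\eta_z^2h_z^{-1/2}\lesssim1.$$
Lemma 1 and (2.6) show that, in the gap,
$$d^2\lesssim\operatorname{dist}(\cdot,K_i)+\operatorname{dist}(\cdot,K_j)\lesssim r+\varepsilon.$$
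Therefore $\int_{\rm gap}d^2|\nabla^2(\theta_jP)|^2\lesssim\eta_z^2+\varepsilon\lesssim\varepsilon$. This proves (3.10).

*Step 2: correcting the positions.* The stream function of $W-W_1$ equals $P_\Gamma$ on $K_i^t$ whenever $K_i\subset\Gamma$. By (2.6), we may apply $E$ to this field. Write
$$W=E(W-W_1)+W_1+W_2.$$
By (3.2), $W_2$ is supported in $N_\varepsilon$, with $\|W_2\|\lesssim\varepsilon$ and $\|\nabla W_2\|\lesssim1$.

The first summand lies in $\mathcal V$ and contributes nothing to (3.7). Since $\nabla V_\Gamma$ is constant and $\int_{\Omega_\Gamma}\nabla W_1=0$, estimates (3.4) and (3.10) give
$$|\mathcal E(V,W_1)|\lesssim\sum_\Gamma\|d^{-1}\nabla(V-V_\Gamma)\|_{L^2(\Omega_\Gamma)}\|d\,\nabla W_1\|\lesssim\varepsilon^{1/2}\|G\|.$$
By (3.5),
$$|\mathcal E(V,W_2)|\lesssim\|\nabla V\|_{L^2(N_\varepsilon)}\lesssim\varepsilon^{1/2}\|G\|.$$
Finally, $\|W_1+W_2\|\lesssim\varepsilon^{1/2}$. This proves (3.7).

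*Step 3: duality.* The first bound in (3.8) is immediate. For the second, solve (3.3) with $G=W-W_0$. Then $\int G\cdot W_0=\mathcal E(V,W_0)=\mathcal E(V,W)$, so (3.7) gives
$$\|G\|^2=\int G\cdot W-\mathcal E(V,W)\lesssim\varepsilon^{1/2}\|G\|.\qquad∎$$

## 4. Proof of Theorem A

Take $t_0$ to be a Lebesgue point of $u:(0,T)\to L^2$ at which $u(t_0)$ is $t_0$-admissible. Almost every time qualifies. Put
$$M=\|\nabla u(t_0)\|+\|f\|_{L^2(J\times\Omega)}.$$

### Step 1: the glued comparison flow

Let $\rho_*=\rho(T)$. Let $\mathcal H$ be the closure of $\mathcal V$ in $L^2(\rho_*d\xi)$, and $\Pi$ the orthogonal projection onto $\mathcal H$. Let $A$ be the positive self-adjoint operator on $\mathcal H$ associated with the form $\mathcal E$ on $\mathcal V$. Lemma 3 applies to every $V\in D(A)$, with $G=\rho_*AV$.

By the spectral theorem, the problem $V'+AV=g$, $V(t_0)=V_0\in\mathcal V$, with $g\in L^2(J;\mathcal H)$, has a unique solution satisfying
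$$[V]:=\|V'\|_{L^2(J;L^2)}+\|AV\|_{L^2(J;L^2)}+\sup_J\|\nabla V\|\lesssim\|\nabla V_0\|+\|g\|_{L^2(J;L^2)}. \tag{4.1}$$
The constant is independent of $|J|$.

For a density $\sigma$, define the residual
$$\mathcal R_\sigma(v;w)=\int\sigma\,(\partial_tv+u\cdot\nabla v-f)\cdot w+\mathcal E(v,w).$$
Let $\hat\rho=\rho_*\circ X_t^{-1}$. If $[V]<\infty$, a change of variables gives, for **every** $W\in H$,
$$\mathcal R_{\hat\rho}(\mathcal T_tV;\mathcal T_tW)=\mathcal E(V,W)+\int\rho_*(V'+\mathcal NV-\tilde f)\cdot W. \tag{4.2}$$
Here $\tilde f=(\nabla X_t)^{\mathsf T}(f\circ X_t)$, and $\mathcal N$ is linear, with
$$\|\mathcal NV\|\lesssim(T-t)\big(\|V'\|+\|AV\|\big)+\|\nabla V\|+\|u\|_{L^4}\|\nabla V\|_{L^4}. \tag{4.3}$$

For the inertial terms, this follows from (2.7). For the viscous term, $\mathcal E(\mathcal T_tV,\mathcal T_tW)-\mathcal E(V,W)$ is the integral of a bilinear expression in $(V,\nabla V)$ and $(W,\nabla W)$. Its coefficients are $O(T-t)$ in $C^1$. They are supported in a fixed compact subset of $F$, because $X_t$ is an isometry near $K$. We can therefore integrate the derivatives off $W$ and apply (3.4). This proves (4.2) and (4.3).

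Ladyzhenskaya's inequality gives $u\in L^4((0,T)\times\Omega)$. By (3.5) and (4.3),
$$\|\mathcal NV\|_{L^2(J;L^2)}\lesssim\big(|J|^{1/2}+\|u\|_{L^4(J\times\Omega)}\big)[V].$$
The prefactor tends to zero as $t_0\to T$.

Let $V_0$ be the $\mathcal E$-orthogonal projection of $\mathcal T_{t_0}^{-1}u(t_0)$ onto $\mathcal V$. By (4.1) and the contraction principle, the linear problem
$$V'+AV=\Pi(\tilde f-\mathcal NV),\qquad V(t_0)=V_0$$
has a solution on all of $J$, with $[V]\lesssim M$.

Put $v=\mathcal T_tV$ and $G=\rho_*(\tilde f-V'-\mathcal NV)$. Then (3.3) holds for almost every $t$, and $\|G\|_{L^2(J;L^2)}\lesssim M$. By (4.2) and Lemma 4,
$$|\mathcal R_{\hat\rho}(v;w)|\lesssim\varepsilon^{1/2}\|G\|\,\|\nabla w\|\qquad\text{for every }t\text{-admissible }w. \tag{4.4}$$

### Step 2: relative energy

Set
$$\varphi=\mathcal T_tEV,\qquad e=v-\varphi,\qquad w=u-\varphi.$$
By (3.2), $E$ extends boundedly to $\mathcal H$, so $\varphi\in L^2(J;H)\cap H^1(J;L^2)$.

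By (2.6), $\varphi(t)$ is rigid within distance $\varepsilon$ of every actual solid $S_i(t)$, and it vanishes near the walls. All its jumps are zero. Thus $w(t)$ is $t$-admissible and has the same jumps as $u(t)$. By (2.1),
$$D(t)\lesssim\|\nabla w(t)\|^2. \tag{4.5}$$
By (3.8) and (3.2),
$$\|w(t_0)\|\lesssim\varepsilon^{1/2}M. \tag{4.6}$$

After a time cutoff and mollification, $\varphi$ may be used in (1.1). The transport equation $\partial_t\rho+\operatorname{div}(\rho u)=0$ gives, for any $\varphi\in L^2H\cap H^1L^2$,
$$\frac{d}{dt}\frac12\int\rho|\varphi|^2=\int\rho\varphi\cdot(\partial_t\varphi+u\cdot\nabla\varphi). \tag{4.7}$$
Before the first contact, every weak solution also satisfies the energy equality
$$\frac{d}{dt}\frac12\int\rho|u|^2+\mathcal E(u,u)=\int\rho f\cdot u \tag{4.8}$$
in distributions. We prove this standard fact in §5.

Add (4.7) and (4.8), and subtract (1.1). For almost every $t_1\in J$ we obtain
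$$\Big[\frac12\int\rho|w|^2\Big]_{t_0}^{t_1}+\nu\int_{t_0}^{t_1}\|\nabla w\|^2dt=-\int_{t_0}^{t_1}\mathcal R_\rho(\varphi;w)\,dt. \tag{4.9}$$

With $g=\partial_tv+u\cdot\nabla v-f$, the residual splits as
$$\mathcal R_\rho(\varphi;w)=\mathcal R_{\hat\rho}(v;w)+\int(\rho-\hat\rho)g\cdot w-\int\rho\,\partial_te\cdot w-\int\rho\,(u\cdot\nabla e)\cdot w-\mathcal E(e,w).$$
The first term is bounded by (4.4). The others are estimated as follows.

- By (2.6), $|\rho-\hat\rho|\lesssim\varepsilon+\mathbf 1_{X_t(N_\varepsilon)}$. By (3.1), the second term is $\lesssim\varepsilon^{1/2}\|g\|\|\nabla w\|$.
- The field $\partial_te$ is supported in $X_t(N_\varepsilon)$. By (2.7) and (3.2), $\|\partial_te\|\lesssim\|V'\|+\|\nabla V\|$. By (3.1), the third term is $\lesssim\varepsilon^{1/2}(\|V'\|+\|\nabla V\|)\|\nabla w\|$.
- The last two terms are $\lesssim(1+\|u\|_{L^4})\|\nabla e\|\|\nabla w\|$. By (3.2) and (3.5), $\|\nabla e\|\lesssim\varepsilon^{1/2}\|\nabla V\|^{1/2}\|AV\|^{1/2}$.

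Consequently $|\mathcal R_\rho(\varphi;w)|\lesssim\varepsilon^{1/2}k(t)\|\nabla w\|$, where
$$k=\|G\|+\|g\|+\|V'\|+\|\nabla V\|+(1+\|u\|_{L^4})\|\nabla V\|^{1/2}\|AV\|^{1/2}.$$
The bound $[V]\lesssim M$, together with (3.5) and $u\in L^4L^4$, gives $\|k\|_{L^2(J)}\lesssim M$.

Apply Young's inequality in (4.9), use (4.6), and let $t_1\to T$. With (4.5), this gives
$$\int_{t_0}^TD\lesssim\int_{t_0}^T\|\nabla w\|^2\lesssim\varepsilon M^2. \tag{4.10}$$

### Step 3: the contradiction

By (2.5), Cauchy–Schwarz and (4.10),
$$\varepsilon=C_0\Big(\int_{t_0}^TD^{1/2}\Big)^2\le C_0(T-t_0)\int_{t_0}^TD\lesssim\varepsilon\,(T-t_0)M^2.$$
Since $\varepsilon>0$, it cancels. There is therefore a constant $c>0$ such that
$$\|\nabla u(t_0)\|^2+\|f\|^2_{L^2((0,T)\times\Omega)}\ge\frac{c}{T-t_0}$$
for almost every $t_0$ near $T$. This contradicts $u\in L^2(0,T;H)$.

Hence there is no contact up to and including time $T$. The distances between solids are continuous on $[0,T]$, so they have a positive minimum. ∎

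## 5. The energy equality before contact

We prove (4.8) near a contact-free time $t_*$. Only $C^1$ boundaries are needed.

Construct $X_t$, $\mathcal T_t$, $\mathcal V$ and $E$ as above, with $t_*$ in place of $T$ and with $\varepsilon$ now a free small parameter. Each solid is its own cluster, so $U=\mathcal T_t^{-1}u$ belongs to $L^\infty L^2\cap L^2\mathcal V$ near $t_*$. The symmetric forms
$$m_t(\Phi,\Psi)=\int\rho\,\mathcal T_t\Phi\cdot\mathcal T_t\Psi=\int\rho(t_*)\,\nabla X_t\Phi\cdot\nabla X_t\Psi$$
are bounded on $L^2$ and Lipschitz in $t$.

Apply (4.7) to $\mathcal T_t\Phi$ for $\Phi$ in a countable dense subset of $\mathcal V$. By density, for almost every $t$,
$$\tfrac12\dot m_t(U,U)=\int\rho u\cdot(B_tu+u\cdot\nabla u). \tag{5.1}$$

Let $j_n$ be even mollifiers in time, and put $U_n=j_n*U$ and $u_n=\mathcal T_tU_n$. Let $\chi(t)$ be smooth and supported near $t_*$. By (3.2), $\chi\mathcal T_tEU_n\to\chi u_n$ in $L^2H\cap H^1L^2$ as $\varepsilon\to0$. Hence $\chi u_n$ may be used in (1.1):
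$$\int\Big\{\chi'm_t(U,U_n)+\chi m_t(U,U_n')+\chi\Big[\int\rho u\cdot(B_tu_n+u\cdot\nabla u_n)-\mathcal E(u,u_n)+\int\rho f\cdot u_n\Big]\Big\}dt=0.$$
Since $j_n'$ is odd, the second term equals
$$\frac12\iint\big(\chi(t)m_t-\chi(s)m_s\big)\big(U(t),U(s)\big)\,j_n'(t-s)\,ds\,dt.$$
This converges to $-\frac12\int(\chi'm_t+\chi\dot m_t)(U,U)\,dt$. Indeed, the expression is uniformly bounded by $C\|U\|_{L^2L^2}^2$, and the limit is clear when $U$ is continuous in time.

The remaining terms converge because $u_n\to u$ in $L^2H$ and $u\in L^4L^4$. Using (5.1), we obtain (4.8) tested against $\chi$. ∎

## 6. Proof of Theorem C

It suffices to treat $1/2<\alpha<1$. We send a heavy disk through an opening of exactly its own diameter.

**Geometry.** Let $\Omega$ be a large disk centred at the origin with two compact convex obstacles $O_\pm$ removed. The obstacles are mirror images under $x\mapsto-x$ and are smooth except at $(\pm1,0)$. We require that $O_+\cap\{x\le1\}=\{(1,0)\}$ and that, near this point,
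$$O_+=\{x\ge1+|y|^{1+\alpha}\}.$$
The body is the unit disk centred at $(0,s)$, with mass $m$. It is disjoint from the obstacles for small $s>0$ and touches them at $s=0$.

**Test fields.** Near $(1,0)$ put
$$b=\sqrt{1-(y-s)^2},\qquad r=1+|y|^{1+\alpha}-b,\qquad\psi_s=1+(x-1)\,\theta\Big(\frac{x-b}{r}\Big).$$
Away from $(\pm1,0)$ the solids stay uniformly apart. Using fixed cutoffs, we can therefore extend $\psi_s$ to a function that is odd in $x$ and equals $x$ near the body, $\pm1$ near $O_\pm$, and $0$ near the outer wall. Both $\psi_s$ and $\partial_s\psi_s$ are uniformly $C^2$ away from $(\pm1,0)$. The field $w_s=\nabla^\perp\psi_s$ equals $(0,1)$ near the body.

In the right-hand gap, $|x-1|\le r$ and
$$r\approx|y|^{1+\alpha}+(y-s)^2\gtrsim|y|^{1+\alpha}+s^2.$$
Differentiation gives
$$|w_s|\lesssim1,\qquad|\partial_sw_s|\lesssim1+\frac{|y-s|}{r},\qquad|\nabla w_s|\lesssim\frac1r+|y|^{\alpha-1}.$$
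Integrating across the gaps, we obtain
$$\|w_s\|_{L^\infty}+\|\partial_sw_s\|\lesssim1,\qquad\|\nabla w_s\|^2\lesssim s^{-2\alpha/(1+\alpha)}. \tag{6.1}$$
The last bound is integrable at $s=0$ because $\alpha<1$.

**The solution.** Start from $s=s_0$ with $u_0=-w_{s_0}$. The strong solution of [6, Theorem 1] is mirror symmetric by uniqueness. The body therefore translates along the vertical axis without rotating. Its downward speed $\sigma=-s'$ is continuous, with $\sigma(0)=1$.

Consider an interval $[0,t_1]$ before contact on which $1/2\le\sigma\le2$. Then $t_1\le2s_0$, and (6.1) gives $\int_0^{t_1}\|\nabla w_{s(t)}\|^2dt\lesssim1$. Let $F(t)$ be the fluid region and set
$$\mathcal K=\sup_{[0,t_1]}\|u\|_{L^2(F(t))}^2+\int_0^{t_1}\|\nabla u\|^2dt,\qquad\Delta=m\sup_{[0,t_1]}|1-\sigma|.$$
The constants below are independent of $m$, $s_0$ and $t_1$. The energy equality gives $\mathcal K\lesssim1+\Delta$.

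Now test (1.1) with $w_{s(t)}$. We have
$$\int\rho u\cdot w_s=-m\sigma+\int_{F(t)}u\cdot w_s.$$
The fields $\partial_sw_s$, $\nabla w_s$ and $\nabla u$ all vanish on the body. In particular, the convective term satisfies
$$\Big|\int\rho u\cdot(u\cdot\nabla w_s)\Big|=\Big|\int_{F(t)}w_s\cdot(u\cdot\nabla u)\Big|\lesssim\|u\|_{L^2(F(t))}\|\nabla u\|.$$
Using (6.1) for the other terms gives
$$\Delta\lesssim1+\mathcal K^{1/2}+s_0^{1/2}\mathcal K.$$

Fix $s_0$ sufficiently small. The two inequalities imply $\Delta\le C$, independently of $m$. Choose $m\ge4C$. Then $3/4\le\sigma\le5/4$ on $[0,t_1]$, and by continuity these bounds persist until contact. Contact therefore occurs no later than time $4s_0/3$. ∎
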